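\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\s}{\mathbf{s}}

\begin{document}

\title{Non-commutative cluster positivity in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A monic polynomial $P$ with $P(0)=1$ determines an automorphism
$$F_P:\quad x\mapsto xyx^{-1},\qquad y\mapsto P(y)x^{-1}$$
of the free skew field on $x$ and $y$. Write $\bar P(t)=t^{\deg P}P(t^{-1})$. Kontsevich conjectured that the iterates of $F_{1+t^r}$ send $x$ and $y$ to non-commutative Laurent polynomials with non-negative coefficients; see \cite{K,DK}. The strongest known form of this statement is the following.

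\begin{thm}[Rupel \cite{R2}]\label{rupel}
Let $P_1,P_2$ be monic with constant term $1$, and put $P_{n+2}=\bar P_n$. Then $F_{P_1}\cdots F_{P_n}$ sends $x$ and $y$ to non-commutative Laurent polynomials. Their coefficients are polynomials over $\ZZ_{\geq0}$ in the coefficients of $P_1$ and $P_2$.
\end{thm}

The Laurent property in Kontsevich's setting is due to Usnich \cite{U} and to Berenstein and Retakh \cite{BR1}. For $P_i=1+t^{r_i}$, positivity was obtained by Di Francesco and Kedem \cite{DK} when $r_1r_2=4$, by Lee \cite{L} and by Lee and Schiffler \cite{LS1} when $r_1=r_2$, and by Rupel \cite{R1} in general.

All of these results have rank two. For commutative cluster algebras \cite{FZ}, positivity holds in every rank, by work of Lee and Schiffler \cite{LS2} and of Gross, Hacking, Keel and Kontsevich \cite{GHKK}. In the non-commutative setting, Berenstein, Huang and Retakh \cite{BR2,BHR} have Laurent expansions for algebras whose mutations are flips of triangulations. Kontsevich's maps belong to a different family. They come from two closed curves on a torus with one hole, and Shende, Treumann and Williams \cite{STW} attach such non-abelian mutations to any configuration of curves on a surface. A mutation is available whenever the chosen curve has no self-intersection.

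In this paper we prove the Laurent property and positivity for this family on surfaces with boundary (Theorem~\ref{main}). The surface, the number of curves, the exchange polynomials and the sequence of mutations are arbitrary. To our knowledge, even the Laurent property is new in this generality. Already in two variables the result applies to any number of mutation directions (Corollary~\ref{torus}), and Theorem~\ref{rupel} is a case with two directions.

The proof gives a formula without signs. We form an ordered product along the circle at infinity of the surface, with one factor for each lift of each curve, and delete the terms that make a full turn around the circle. We then show that this expression commutes with mutation. The plan of proving positivity through a mutation-invariant positive expression is that of \cite{GHKK}, from which we borrow the letter $\vartheta$, but we use no scattering diagram. The homeomorphism in Lemma~\ref{quake} is an earthquake in the sense of Thurston \cite{T}. The proof needs only standard facts about hyperbolic surfaces.

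\section{Main Result}

Let $\Sigma$ be a compact connected oriented surface with non-empty boundary and negative Euler characteristic. Give it a hyperbolic metric with geodesic boundary. Its fundamental group $\Gamma$ is free, and acts on the hyperbolic plane and on the circle at infinity $\RR/\ZZ$. Let $\Omega$ be the complement of the limit set in this circle. Then $\Omega$ is dense, $\Gamma$ acts freely on it, and $\Omega/\Gamma$ is a copy of $\partial\Sigma$.

Let $R$ be a ring of polynomials over $\ZZ$ in commuting variables, and let $R_+$ consist of those with non-negative coefficients. Let $K$ be the free skew field containing $R[\Gamma]$.

\begin{defn}
An \emph{arc} $[p,q]$ is a pair of points of $\Omega$, taken modulo $\Gamma$. It is \emph{simple} if the geodesic from $p$ to $q$ crosses none of its translates. For $u=\sum u_gg$ we write $[p,uq]=\sum u_g[p,gq]$. With $p$ and $q$ fixed, this identifies combinations of the arcs $[p,gq]$ with non-commutative Laurent polynomials $u\in R[\Gamma]\subset K$. For $p=q$ the arcs are the loops at a base point on $\partial\Sigma$.
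\end{defn}

\begin{defn}
A \emph{curve} is the conjugacy class $C(g)$ of an element $g\neq1$ that is not a proper power. Its \emph{lines} are the oriented axes of its elements. For a line $\ell$, let $t_\ell$ be the corresponding element, with repelling fixed point $\ell^-$ and attracting fixed point $\ell^+$. Let $I_\ell$ be the open interval of the circle that runs in the positive direction from $\ell^-$ to $\ell^+$. A crossing of $\ell$ \emph{enters} $\ell$ if it goes towards the side of $I_\ell$, and \emph{leaves} $\ell$ otherwise. A curve is \emph{simple} if its lines are pairwise disjoint.
\end{defn}

The stabilizer of $\ell^\pm$ in $\Gamma$ is generated by $t_\ell$. Only finitely many lines of a given curve separate two given points of $\Omega$. The lines of a simple curve cut the plane into \emph{regions}, which are the vertices of a tree. Each point of $\Omega$ lies at infinity of exactly one region, and we also use the point as a name for that region.

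\begin{defn}\label{mutation}
A \emph{seed} $\s$ is a finite list of pairs $(C_i,f_i)$, where $C_i$ is a curve and $f_i\in R_+[t]$ is monic with $f_i(0)=1$. Repetitions are allowed. A \emph{cluster variable} of $\s$ is a simple arc that enters no line of any $C_i$.

Suppose that $C_k$ is simple. Put $f=f_k$, $d=\deg f$ and
$$\psi(t)=t^{-d}f(t)=\bar f(t^{-1}).$$
For regions $X,Y$ of $C_k$, define
$$\tau(X,Y)=\prod_{\ell\text{ entered}}t_\ell^{\,d},\qquad M(X,Y)=\prod_{\ell}\psi(t_\ell)^{\epsilon(\ell)}\in K.$$
Here $\ell$ runs over the lines of $C_k$ in the order in which they are crossed from $X$ to $Y$, and $\epsilon(\ell)$ is $-1$ if $\ell$ is entered and $+1$ if it is left. Put
$$\mu_k[p,q]=[p,M(p,q)q],\qquad T_k[p,q]=[p,\tau(p,q)q],$$
and extend $\mu_k$ linearly.

The \emph{mutated seed} $\mu_k\s$ has $(C_k^{-1},\bar f)$ in position $k$, and $(C_j',f_j)$ in position $j\neq k$. To define $C_j'$, take $t\in C_j$ and a region $X$ that meets its axis, and let $C'_j$ be the class of $\tau(X,tX)\,t$. If $C_j=C_k^{\pm1}$, put $C_j'=C_j$.
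\end{defn}

Thus $C_j'$ follows $C_j$ and makes $d$ turns around $C_k$ each time it enters $C_k$. Moving $X$ along the axis conjugates $\tau(X,tX)t$, and Lemma~\ref{quake} shows that this element is not a proper power. Since $M(X,Y)M(Y,Z)=M(X,Z)$, the map $\mu_k$ is a ring homomorphism on loops at a base point. For $f=1+t$ these operations are modelled on those of \cite{STW}.

\begin{exmp}\label{ex1}
Let $\Sigma$ be the one-holed torus, with $\Gamma=\langle x,y\rangle$ and boundary loop $xyx^{-1}y^{-1}$. Identify $g\in\Gamma$ with $[p,gp]$. The limit set consists of the infinite reduced words. Orient $\Sigma$ so that, starting at $p$, we meet the words beginning with $x,y^{-1},x^{-1},y$ in this order.

Among the lines of $C(y)$ and $C(x^{-1})$, the arc $x^{-1}$ crosses only the axis of $y$, and the arc $y^{-1}$ crosses only the axis of $x^{-1}$. Both crossings enter. So $x$ and $y$ are cluster variables of any seed with these two curves. Mutation at the pair $(C(y^{-1}),\bar P)$ is the homomorphism
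\begin{equation}\label{nu}
x^{-1}\mapsto P(y)x^{-1},\qquad y\mapsto y.
\end{equation}
\end{exmp}

To write the formula, we lift the circle to $\RR$. Let $\hat\Gamma$ be the group of all lifts of elements of $\Gamma$. Every element other than $1$ has exactly one lift with fixed points. From now on $t_\ell$ denotes this lift. Then $q\in I_\ell$ if and only if $t_\ell q>q$.

\begin{defn}\label{theta}
Let $a=[p,q]$ with $p\leq q<p+1$. For each $i$ and each line $\ell$ of $C_i$, put
$$\Phi_{i,\ell}=\begin{cases} f_i(t_\ell)&\text{if } q\in I_\ell,\\ \bar f_i(t_\ell^{-1})&\text{if } q\notin I_\ell.\end{cases}$$
Consider the product
\begin{equation}\label{product}
\prod_{(i,\ell)\,:\;p<\ell^-<q}\Phi_{i,\ell},
\end{equation}
with factors arranged from left to right by increasing $\ell^-$. Factors with the same $\ell^-$ commute. A \emph{term} is obtained by picking one nonzero monomial from each factor, with the constant $1$ picked from all but finitely many. It has the form $\lambda u$ with $\lambda\in R_+$ and $u\in\hat\Gamma$. It \emph{survives} if $uq<p+1$. Define
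$$\vartheta_\s(a)=\sum_{\lambda u\text{ survives}}\lambda\,[p,uq].$$
We call $\vartheta_\s(a)$ \emph{finite} if only finitely many terms survive.
\end{defn}

Here is our main result.

\begin{thm}\label{main}
Let $\s$ be a seed.

\textup{(a)} Suppose that $C_k$ is simple, and let $a$ be any arc. Then $\vartheta_\s(a)$ is finite if and only if $\vartheta_{\mu_k\s}(T_ka)$ is finite. In that case
$$\mu_k\big(\vartheta_\s(a)\big)=\vartheta_{\mu_k\s}(T_ka).$$

\textup{(b)} Let $a$ be a cluster variable of $\s$. Let $\s_N=\mu_{k_N}\cdots\mu_{k_1}\s$ be obtained by any sequence of mutations, each made at a curve that is simple at that step. Then
$$\mu_{k_N}\cdots\mu_{k_1}(a)=\vartheta_{\s_N}(T_{k_N}\cdots T_{k_1}a),$$
and the right-hand side is finite. In particular, $\mu_{k_N}\cdots\mu_{k_1}(a)$ is a non-commutative Laurent polynomial with coefficients in $R_+$.
\end{thm}

Only the curve being mutated has to be simple. No assumption is made on how the curves intersect.

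\begin{exmp}\label{ex2}
In Example~\ref{ex1}, take the seed $(C(y),P_1)$, $(C(x^{-1}),P_2)$ and the arc $a=xy^{-1}x^{-1}$. The infinite words between $p$ and $q$ are those that begin with $x$. Among the factors of \eqref{product} are, in this order,
$$P_2(x^{-1}),\quad\ldots,\quad P_1(x^2yx^{-2}),\quad P_1(xyx^{-1}).$$
The terms that use $x^{-j}$ from the first of these, and anything from the last $j$, all survive. They add up to
$$P_2\big(P_1(y)x^{-1}\big)\,xy^{-1}x^{-1}=F_{P_1}F_{P_2}(y).$$
By Section~\ref{sec4} this is $\vartheta_\s(a)$, so no other term survives.
\end{exmp}

\section{Proofs}

Fix $k$ with $C_k$ simple, keep $f,d,\psi$ as in Definition~\ref{mutation}, and put $\s'=\mu_k\s$. A line is a line of $C_k$ unless another curve is named. We identify $\Omega$ with its preimage in $\RR$, on which $\hat\Gamma$ acts freely. Products of the $t_\ell$, including $\tau(X,Y)$, are taken in $\hat\Gamma$.

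Let $\Psi(X,Y)$ be the ordered product of the $\psi(t_\ell)$ over the lines entered on the way from $X$ to $Y$. Let $\Psi'(X,Y)$ be the same product over the lines left. Define linear maps
$$S[p,q]=[p,\Psi(p,q)q],\qquad S'[p,q]=[p,\Psi'(p,q)q].$$

\begin{lem}\label{mainlemma}
For every arc $a$ there is a family $(w_\alpha)$ of finite $R_+$-combinations of arcs with the following property. The surviving terms of $\vartheta_\s(a)$ can be grouped into finite blocks with sums $S(w_\alpha)$, and those of $\vartheta_{\s'}(T_ka)$ into finite blocks with sums $S'(w_\alpha)$.
\end{lem}

We will use two observations repeatedly.

(O1) Let $\ell_1,\ldots,\ell_n$ be the lines crossed from $X$ to $Y$. Put $t_r=t_{\ell_r}$ and $g=t_1^{a_1}\cdots t_n^{a_n}$. Each $t_r$ preserves both regions adjacent to $\ell_r$. Hence the lines crossed from $X$ to $gY$ are $\ell_r'=t_1^{a_1}\cdots t_{r-1}^{a_{r-1}}\ell_r$, and $\ell'_r$ is entered exactly when $\ell_r$ is. For rational functions $\chi_r$ we then have
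$$\chi_1(t_{\ell_1'})\cdots\chi_n(t_{\ell_n'})\,g=\chi_1(t_1)t_1^{a_1}\cdots\chi_n(t_n)t_n^{a_n}.$$

(O2) Suppose that $s_r\in\hat\Gamma$ fixes $\eta_r$, where $\eta_1\leq\cdots\leq\eta_n$. If $e\in\ZZ$ and $z>\eta_n+e$, then $s_1\cdots s_nz>\eta_1+e$. This holds because each $s_r$ is increasing and fixes $\eta_r+e$.

\begin{lem}
Theorem~\ref{main} follows from Lemma~\ref{mainlemma}.
\end{lem}

\begin{proof}
(a) All coefficients lie in $R_+$, so each of the two sums is finite exactly when $w_\alpha=0$ for almost all $\alpha$. A term of $S[p,q]$ is a multiple of $[p,t_1^{a_1}\cdots t_n^{a_n}q]$. By (O1), $\mu_k$ replaces each $t_r^{a_r}$ by $\psi(t_r)^{\epsilon(\ell_r)}t_r^{a_r}$. On summing over all terms, the factors at entered lines cancel and those at the other lines remain. So $\mu_kS=S'$, which proves (a).

(b) By (a), it is enough to show that $\vartheta_\s(a)=a$ for a cluster variable $a=[p,q]$. Let $u=s_1\cdots s_n$, with $n\geq1$, be the product of the nonconstant monomials picked in some term. The definition of $\Phi_{i,\ell}$ gives $s_rq>q$ for all $r$. Therefore $uq\geq s_1q$.

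Let $s_1$ come from a line $\ell$ of $C_i$. The arc does not enter $\ell$, so both endpoints of $\ell$ lie in $(p,q)$. Hence $q$ and $p+1$ lie between the same two consecutive fixed points of $s_1$. If $s_1q<p+1$, then
$$q<s_1q<p+1<s_1(p+1),$$
and the geodesic from $p$ to $q$ crosses its translate by $s_1$. This is impossible for a simple arc. So $uq\geq p+1$, and only the constant term survives.
\end{proof}

Call a pair $(u,u')$ of elements of $R[\hat\Gamma]$ \emph{matched from $X$ to $Y$} if there are finitely many $\lambda_g\in R_+$ such that
$$u=\sum_g\lambda_g\Psi(X,gY)\,g,\qquad u'=\sum_g\lambda_g\Psi'(X,gY)\,g.$$
For example, $(g,g)$ is matched from $gY$ to $Y$.

\begin{lem}\label{matched}
If $(u,u')$ is matched from $X$ to $Y$ and $(v,v')$ is matched from $Y$ to $Z$, then $(uv,u'v')$ is matched from $X$ to $Z$.
\end{lem}

\begin{proof}
We have $g\Psi(Y,Z)=\Psi(gY,gZ)g$, and likewise for $\Psi'$. Also, right multiplication by $g$ turns a pair matched from $X$ to $gZ$ into a pair matched from $X$ to $Z$. So it suffices to treat the pair
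$$\big(\Psi(X,Y)\Psi(Y,Z),\ \Psi'(X,Y)\Psi'(Y,Z)\big).$$
We use induction on the number of lines between $Y$ and $Z$. The case $Y=Z$ is clear. Otherwise let $\ell$ be the first line on the way from $Y$ to $Z$, and let $Y_1$ be the region just beyond it.

If $\ell$ does not separate $X$ from $Y$, the pair is $(\Psi(X,Z),\Psi'(X,Z))$. If it does, then $\ell$ is entered once and left once. Writing $\psi(t)=\sum_jc_jt^{-j}$, we get
\begin{align*}
\Psi(X,Y)\Psi(Y,Z)&=\Psi(X,Y_1)\,\psi(t_\ell)\,\Psi(Y_1,Z)\\
&=\sum_jc_j\Psi(X,Y_1)\Psi(Y_1,t_\ell^{-j}Z)\,t_\ell^{-j}.
\end{align*}
The same identity holds for $\Psi'$. The induction hypothesis applies to each summand.
\end{proof}

For the rest of this section fix $q\in\Omega$. For a region $X$ put $E_X=\tau(X,q)^{-1}$, and for $z\in\Omega$ put $E(z)=E_z\,z$. Then $E(q)=q$ and
\begin{equation}\label{Tk}
T_k[p,q]=[E(p),q].
\end{equation}

\begin{lem}\label{quake}
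\textup{(a)} The map $E$ extends to an increasing homeomorphism of $\RR$ that commutes with $z\mapsto z+1$. It agrees with $E_X$ on the endpoints of the lines that bound $X$, and it permutes the oriented lines.

\textup{(b)} For $j\neq k$, the class $C_j'$ is a curve. There is a bijection $m\mapsto m'$ from the lines of $C_j$ to those of $C_j'$ such that $(m')^-=E(m^-)$ and
$$E(t_mz)=t_{m'}E(z)\quad\text{for all $z$ slightly larger than }m^-.$$
Moreover, $q\in I_m$ if and only if $q\in I_{m'}$.
\end{lem}

\begin{proof}
(a) For a line $\ell$ with $q\in I_\ell$, let $h_\ell$ be the homeomorphism of $\RR$ that is the identity on the side of $q$ and equals $t_\ell^{-d}$ on the other side. On any finite subset of $\Omega$, the map $E$ agrees with a finite composite of the $h_\ell$, in which lines farther from $q$ are applied first. So $E$ is increasing on $\Omega$. By (O1), the same construction with $-d$ in place of $d$ gives its inverse. An increasing bijection of a dense set extends to a homeomorphism.

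Let $X$ be the region adjacent to a line $\ell$ on the side of $q$. Then $E$ maps each interval of $\RR$ lying beyond $\ell$ into the image of that interval under $E_X$. The inverse maps this image back, so $E$ and $E_X$ agree at the endpoints. For the other region $Y$ adjacent to $\ell$, the element $E_X^{-1}E_Y$ is a power of $t_\ell$ and fixes these endpoints. Thus $E$ sends lines to lines, and so does its inverse.

(b) Put $t=t_m$ and $\eta=m^-$. We choose a region $X$ as follows.
\begin{itemize}
\item If $m$ lies in a region, let $X$ be that region.
\item If $m$ is an axis of $C_k$, let $X$ be the adjacent region on the side of $I_m$.
\item Otherwise let $X$ be a region meeting $m$, so far back towards $\eta$ that the path in the tree from $X$ to $q$ passes through $tX$.
\end{itemize}
In the first two cases $tX=X$. In all cases, if $z\in\Omega$ is slightly larger than $\eta$, the path from $z$ to $q$ passes through $X$ and then $tX$. With $A=\tau(tX,q)$, this gives
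$$\tau(z,q)=\tau(z,X)\,\tau(X,tX)\,A,\qquad \tau(tz,q)=t\,\tau(z,X)\,t^{-1}A.$$
Hence the element
\begin{equation}\label{tprime}
t'=\tau(tz,q)^{-1}\,t\,\tau(z,q)=A^{-1}\,t\,\tau(X,tX)\,A
\end{equation}
is independent of $z$ and lifts an element of $C_j'$. It satisfies $E(tz)=t'E(z)$. By continuity, $E(\eta)$ is a repelling fixed point of $t'$. We let $m'$ be the axis of $t'$.

This computation applies to every nontrivial element $t$, and also to $E^{-1}$, with $-d$ in place of $d$. Two elements of $\hat\Gamma$ that agree on an interval are equal, so the two computations are inverse to each other. In particular, twisting $C_j'$ by $-d$ gives back $C_j$, and every element of $C_j'$ comes from an element of $C_j$. A root of $t'$ would give a root of $t$, so $C_j'$ is a curve.

Finally, fix $z$ as above. The map $\zeta\mapsto\tau(z,q)^{-1}\tau(z,\zeta)\zeta$ is increasing on $\Omega$, by the argument for (a). It fixes $q$, and by \eqref{tprime} it sends $t^{-1}q$ to $t'^{-1}q$. So $tq>q$ if and only if $t'q>q$.
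\end{proof}

Write $\Phi_\ell$ for $\Phi_{k,\ell}$. It equals $f(t_\ell)$ if $q\in I_\ell$, and $\psi(t_\ell)$ otherwise. In $\s'$ the line $\ell$ is reversed and $f$ is replaced by $\bar f$. By Definition~\ref{theta}, these two changes leave the factor $\Phi_\ell$ as it is. Only its position in the product changes, from $\ell^-$ to $\ell^+$. We therefore put
$$\Pi(\xi,\zeta)=\prod_{\xi<\ell^-\leq\zeta}\Phi_\ell,\qquad \Pi'(\xi,\zeta)=\prod_{\xi<\ell^+\leq\zeta}\Phi_\ell,$$
ordered by $\ell^-$ and by $\ell^+$ respectively, and expanded into terms as before.

\begin{lem}\label{piece}
Let $\xi,\zeta\in\Omega$ satisfy $\xi\leq\zeta\leq q<\xi+1$. Consider the two products
$$\Pi(\xi,\zeta)\qquad\text{and}\qquad E_\xi^{-1}\,\Pi'\big(E(\xi),E(\zeta)\big)\,E_\zeta.$$
Every term $\lambda u$ of either product has $u\zeta\geq\xi$. After some terms with $u\zeta>\xi+1$ are discarded, the remaining terms of the two products can be grouped into corresponding finite blocks, whose sums are matched from $\xi$ to $\zeta$.
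\end{lem}

\begin{proof}
The first assertion follows from (O2). For the second product, we apply (O2) to $\Pi'(E(\xi),E(\zeta))$ and then translate by $E_\xi^{-1}$.

Let $Y_0,\ldots,Y_n$ be the regions on the way from $\xi$ to $\zeta$, and let $\ell_r$ be the line between $Y_{r-1}$ and $Y_r$. Exactly one endpoint of $\ell_r$ lies in $(\xi,\zeta)$. It is $\ell_r^-$ if $\ell_r$ is entered, and $\ell_r^+$ if $\ell_r$ is left. Any other line with an endpoint in $(\xi,\zeta)$ has both endpoints there, and we call it \emph{inner}. The subintervals of $(\xi,\zeta)$ spanned by inner lines are nested or disjoint. Each lies in a maximal one, and the maximal inner lines are those that bound some $Y_r$.

\emph{The discarded terms.} Suppose that a term of $\Pi(\xi,\zeta)$ picks a nonconstant monomial at an inner line that is not maximal. Let $(\alpha,\beta)$ be the maximal interval containing it. Write $u=u_1u_2u_3$, where the three parts collect the monomials in positions $\leq\alpha$, in $(\alpha,\beta)$, and $\geq\beta$. By (O2), $u_3\zeta>\beta$.

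Let $s$ be one of the nonconstant monomials in $u_2$. Both endpoints of its line lie in $(\alpha,\beta)$, and $sq>q$. So $s$ moves every point of $[\beta,\alpha+1]$ to the right. If $s\beta<\alpha+1$, the line spanning $(\alpha,\beta)$ would cross its image under $s$, although $C_k$ is simple. Hence $s\beta\geq\alpha+1>\beta$.

It follows that $u_2u_3\zeta>\alpha+1$, and then $u\zeta>\xi+1$ by (O2). The same argument applies to $\Pi'(E(\xi),E(\zeta))$. We discard all such terms from both products.

\emph{The blocks.} By Lemma~\ref{quake}(a), $E$ carries the lines $\ell_r$ and the maximal inner lines of $(\xi,\zeta)$ to those of $(E(\xi),E(\zeta))$. It preserves their order and orientation, and it fixes $q$. So if $\ell$ bounds $Y_r$, then
$$\Phi_{E\ell}=E_{Y_r}\Phi_\ell E_{Y_r}^{-1}.$$
The maximal inner lines span disjoint intervals, so they occur in the same order whichever endpoint is used.

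A block is given by a choice of monomials at the maximal inner lines. Let $\lambda$ be the product of their coefficients. Let $h_r$ be the product of the group elements chosen at the lines bounding $Y_r$, so that $h_rY_r=Y_r$. The sums of the two corresponding blocks are
$$\lambda\,h_0G_1h_1\cdots G_nh_n\qquad\text{and}\qquad\lambda\,h_0G'_1h_1\cdots G'_nh_n,$$
where, with $D_r=E_{Y_{r-1}}^{-1}E_{Y_r}=\tau(Y_{r-1},q)\,\tau(Y_r,q)^{-1}$,
$$(G_r,G_r')=\begin{cases}(\Phi_{\ell_r},\,D_r)&\text{if $\ell_r$ is entered},\\ (1,\,\Phi_{\ell_r}D_r)&\text{if $\ell_r$ is left}.\end{cases}$$
There are four cases. Writing $t=t_{\ell_r}$, they are as follows.
$$\begin{array}{l|c|c|c}
&\Phi_{\ell_r}&D_r&(G_r,G_r')\\ \hline
\text{entered},\ q\in I_{\ell_r}&\psi(t)t^d&t^d&(\psi(t)t^d,\ t^d)\\
\text{entered},\ q\notin I_{\ell_r}&\psi(t)&1&(\psi(t),\ 1)\\
\text{left},\ q\in I_{\ell_r}&\psi(t)t^d&t^{-d}&(1,\ \psi(t))\\
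\text{left},\ q\notin I_{\ell_r}&\psi(t)&1&(1,\ \psi(t))
\end{array}$$
In each case $(G_r,G'_r)$ is matched from $Y_{r-1}$ to $Y_r$. Also $(h_r,h_r)$ is matched from $Y_r$ to $Y_r$. Lemma~\ref{matched} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{mainlemma}]
Let $a=[p,q]$ with $p\leq q<p+1$. By \eqref{Tk}, we compute $\vartheta_{\s'}(T_ka)$ on the interval $(E(p),q)$.

Fix a choice of monomials at the factors $\Phi_{j,m}$ of \eqref{product} with $j\neq k$. Let $\eta_1<\cdots<\eta_n$ be the positions at which a nonconstant monomial is picked. Let $g_i$ be the product of the group elements picked at $\eta_i$. By Lemma~\ref{quake}(b), these choices correspond bijectively to the analogous choices for $\s'$, and the coefficients agree. The positions become $\eta_i'=E(\eta_i)$. The elements become $g_i'$, where $E(g_iz)=g_i'E(z)$ for $z$ slightly larger than $\eta_i$.

Apart from their common coefficient, the terms that extend these two choices are the terms of
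\begin{gather}
\Pi(p,\eta_1)\,g_1\,\Pi(\eta_1,\eta_2)\,g_2\cdots g_n\,\Pi(\eta_n,q),\label{old}\\
\Pi'(E(p),\eta'_1)\,g'_1\,\Pi'(\eta'_1,\eta'_2)\,g'_2\cdots g'_n\,\Pi'(\eta'_n,q).\label{new}
\end{gather}

We now move the cutting points into $\Omega$. Choose $\xi_i\in\Omega$ slightly larger than $\eta_i$, and put $\zeta_i=g_i\xi_i$, which is also slightly larger than $\eta_i$. We have $g_i\Phi_\ell g_i^{-1}=\Phi_{g_i\ell}$ unless $\ell$ separates $q$ from $g_i^{-1}q$. There are only finitely many such lines, so we may assume that none of them has an endpoint in $(\eta_i,\xi_i]$. Then, term by term,
$$g_i\,\Pi(\eta_i,\xi_i)=\Pi(\eta_i,\zeta_i)\,g_i.$$
For $\xi_i$ close enough to $\eta_i$, we likewise have $g_i'E(\xi_i)=E(\zeta_i)$ and
$$g'_i\,\Pi'(\eta'_i,E(\xi_i))=\Pi'(\eta'_i,E(\zeta_i))\,g'_i.$$
Since $\hat\Gamma$ acts freely on $\Omega$, it follows that $g_i'=E_{\zeta_i}g_iE_{\xi_i}^{-1}$.

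Put $\xi_0=p$ and $\zeta_{n+1}=q$. Let $U_i$ and $U_i'$ be the two products of Lemma~\ref{piece} for the pair $(\xi_i,\zeta_{i+1})$. Since $E_q=1$, the products \eqref{old} and \eqref{new} are, term by term,
$$U_0g_1U_1\cdots g_nU_n\qquad\text{and}\qquad E_p\cdot U'_0g_1U'_1\cdots g_nU'_n.$$
We remove the factor $E_p$ by translating the arcs, using $[E(p),E_puq]=[p,uq]$. In both products, a term $\lambda u$ then contributes $\lambda[p,uq]$ and survives exactly when $uq<p+1$.

Write $u=u_0g_1u_1\cdots g_nu_n$. We have $u_i\zeta_{i+1}\geq\xi_i$ and $g_i\xi_i=\zeta_i$ for all $i$. So if some $u_i$ was discarded in Lemma~\ref{piece}, then $uq>p+1$ and the term does not survive.

Group the other terms by choosing one block for each $i$. The pair $(g_i,g_i)$ is matched from $\zeta_i$ to $\xi_i$. By Lemmas~\ref{matched} and~\ref{piece}, corresponding groups have sums
$$\sum_g\lambda_g\Psi(p,gq)\,g\qquad\text{and}\qquad\sum_g\lambda_g\Psi'(p,gq)\,g$$
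with the same $\lambda_g\in R_+$.

It remains to select the surviving terms. Let $u$ occur in $\Psi(p,gq)g$ or in $\Psi'(p,gq)g$. If no line separates $p$ from $gq$, then $u=g$. Otherwise the separating lines cut off nested intervals of $\RR$ around $gq$, and each $t_\ell$ preserves its own interval. So $uq$ and $gq$ both lie in the largest of these intervals, which contains no point of $p+\ZZ$. In either case, $uq<p+1$ if and only if $gq<p+1$.

Thus the surviving terms of the two groups add up to $S(w)$ and $S'(w)$, where
$$w=\sum_{g\,:\,gq<p+1}\lambda_g\,[p,gq].$$
Multiplying by the common coefficient, and letting all the choices vary, we obtain the family $(w_\alpha)$.
\end{proof}

\section{The one-holed torus}\label{sec4}

We first compare Theorem~\ref{main} with the known rank two result. Use the notation of Example~\ref{ex1}, and let $\rho$ be the automorphism $x\mapsto xyx^{-1}$, $y\mapsto x^{-1}$ of $\Gamma$. It fixes $xyx^{-1}y^{-1}$. So it is induced by an orientation-preserving homeomorphism of $\Sigma$ that fixes the boundary, and it commutes with the construction of $\vartheta$. The map $F_P$ is $\rho$ followed by the mutation \eqref{nu}.

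With $P_{n+2}=\bar P_n$ for all $n\in\ZZ$, let $\s_n$ consist of the pairs
$$(C(x^{-1}),\bar P_n),\qquad (C(y),P_{n+1}).$$
Applying $\rho$ gives $(C(y^{-1}),\bar P_n)$ and $(C(x^{-1}),P_{n+1})$. The curve $C(x^{-1})$ does not enter $C(y^{-1})$, so mutation at the first pair yields $\s_{n-1}$, up to the order of the pairs. The arcs $x$ and $y$ are cluster variables of $\s_n$. By Theorem~\ref{main},
$$F_{P_1}\cdots F_{P_n}(x)=\vartheta_{\s_0}(g),\qquad F_{P_1}\cdots F_{P_n}(y)=\vartheta_{\s_0}(h),$$
where $g,h\in\Gamma$ are obtained from $x,y$ by applying $\rho$ and the maps $T_k$ alternately. Taking the coefficients of $P_1,P_2$ to be indeterminates, we recover Theorem~\ref{rupel}.

Now allow more curves. Identify $H_1(\Sigma)$ with $\ZZ^2$ through the basis $x,y$. Each primitive vector is the class of exactly one simple curve.

\begin{cor}\label{torus}
Let $v_1,\ldots,v_n$ be primitive vectors in $\ZZ_{\leq0}\times\ZZ_{\geq0}$, and let $f_1,\ldots,f_n\in R_+[t]$ be monic with constant term $1$. Consider the seed formed by the corresponding simple curves. Every sequence of mutations of this seed is defined, and it sends $x$ and $y$ to non-commutative Laurent polynomials with coefficients in $R_+$.
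\end{cor}

\begin{proof}
On the one-holed torus, all crossings of a simple curve or simple arc with a given simple curve have the same direction. Hence $C_j'$ is either $C_j$ or its image under a power of the Dehn twist about $C_k$. So all curves stay simple.

By Example~\ref{ex1}, a path of class $w$ enters the curve of class $v$ a total of $\det(v,w)$ times, counted with sign. For $v=v_i$ and $w=(1,0)$ or $(0,1)$, this number is at most $0$. Thus $x$ and $y$ are cluster variables, and Theorem~\ref{main}(b) applies.
\end{proof}

Each mutation here is conjugate to a map \eqref{nu} by an automorphism of the free group. It acts on the vectors by
$$v_k\mapsto-v_k,\qquad v_j\mapsto v_j+\deg(f_k)\max\big(\det(v_k,v_j),0\big)\,v_k\quad(j\neq k).$$
Theorem~\ref{rupel} corresponds to the two vectors $(0,1)$ and $(-1,0)$. Adding $(-1,1)$ already gives a family of rank three, with seeds whose quivers have oriented cycles.

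\begin{rem}
Every connected quiver with at least one arrow and with no loops or $2$-cycles arises from a seed. Take one annulus for each vertex and plumb them once for each arrow. The arcs across the annuli, suitably directed, are cluster variables, and Theorem~\ref{main} covers every sequence of mutations that can be performed. Deciding which sequences can be performed is a separate topological problem, raised in \cite{STW}. Casals and Gao \cite{CG} show that all sequences can be performed for their configurations attached to positive braids.

We leave two questions open. We do not know whether Theorem~\ref{main}(b) extends to every non-simple arc that enters no curve, although positivity does hold for products of cluster variables. We also do not know whether the finite $\vartheta_\s(a)$ span the Laurent polynomials that remain Laurent under all mutations.
\end{rem}

\end{document}
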